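# Complete ionization of the hydrogen atom by a periodic dipole field of arbitrary strength, frequency and polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional hydrogen atom in a nonzero monochromatic dipole field has no Floquet bound states. Its monodromy operator has purely absolutely continuous spectrum, and every initial state ionizes completely. There are no exceptional amplitudes, frequencies or polarizations. The same holds for fields with finitely many harmonics, for one-electron molecules with fixed nuclei, and for compactly supported potentials with at most Coulomb singularities.

## 1. Results

Consider, on $L^2(\mathbb R^3)$,
$$i\partial_t\Psi=\big(-\Delta+V(x)+\mathcal E(t)\cdot x\big)\Psi,\qquad \mathcal E(t)=\sum_{j=1}^N(A_j\cos j\omega t+B_j\sin j\omega t),\tag{1.1}$$
where $\omega>0$, $A_j,B_j\in\mathbb R^3$ and $(A_N,B_N)\ne0$. The system *ionizes completely* if every solution satisfies
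$$\lim_{t\to\pm\infty}\int_{|x|<R}|\Psi(t,x)|^2dx=0\qquad\text{for all }R.\tag{1.2}$$

**Theorem A.** *Let $V=-Z/|x|$ with $Z>0$. For every field of the form (1.1), the monodromy operator has purely absolutely continuous spectrum and the system ionizes completely.*

More generally, let $V$ be real and measurable, and assume the following.

- **(V1)** $|V(x)|\le C\sum_j|x-R_j|^{-1}$ for finitely many points $R_j$.
- **(V2)** $V(x)=-Z/|x|+O(|x|^{-2})$ at infinity, for some $Z\in\mathbb R$.
- **(V3)** For each unit vector $e$ there is a complex Radon measure $\mu$ on $\{(k,\ell)\in(0,\infty)\times e^\perp:|\ell|\le k\}$ such that $\int e^{-kX}d|\mu|=O(1/X)$ as $X\to\infty$, and
$$V(x)=\int e^{-k\,e\cdot x+i\ell\cdot x}\,d\mu(k,\ell)\qquad\text{when }e\cdot x\text{ is large}.$$

Condition (V3) concerns only the tail of $V$. Weyl's formula
$$\frac{e^{-\sigma|x|}}{|x|}=\frac1{2\pi}\int_{e^\perp}e^{-k\,e\cdot x+i\ell\cdot x}\,\frac{d\ell}{k},\qquad k=\sqrt{\sigma^2+|\ell|^2},\quad e\cdot x>0,\tag{1.3}$$
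verifies it for Coulomb and Yukawa potentials. It is preserved by translations, sums, products and changes on a compact set. In particular, (V1)–(V3) hold for $-\sum_jZ_j|x-R_j|^{-1}$ plus any bounded compactly supported potential, with $Z=\sum_j Z_j$.

**Theorem B.** *Assume (V1)–(V3), and let the field be as in (1.1).*

1. *The monodromy operator has no singular continuous spectrum. It has no eigenvalue except possibly at the threshold defined below.*
2. *If $Z>0$, or if $V$ has compact support, the threshold is not an eigenvalue either, and the system ionizes completely.*

Theorem A is a special case. We obtain no decay rate and do not treat several electrons.

### Previous results

Costin, Lebowitz and Rokhlenko [1] proved complete ionization, for all amplitudes and frequencies, for a one-dimensional $\delta$-well of sinusoidally varying strength. For other periodic modulations of that well, Floquet bound states can exist [2]. Later results for forcing of arbitrary size include:

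- dipole fields as in (1.1) acting on the one-dimensional $\delta$-well, by Costin, Lebowitz and Stucchio [3];
- the three-dimensional Coulomb potential with a compactly supported radial forcing $\Omega(|x|)\sin\omega t$ in place of the dipole term, by Costin, Lebowitz and Tanveer [4];
- a one-dimensional step model of photoemission [5].

For the three-dimensional dipole problem, Yajima [6] and Graffi and Yajima [7] developed the resonance theory. It gives conditional ionization results for weak fields; see the discussion in [3, 4]. Møller and Skibsted [8] proved absence of singular continuous spectrum, local decay estimates, and exponential decay of non-threshold eigenfunctions for AC-Stark systems. See also [9].

These works leave open whether (1.1) has Floquet bound states at a given field strength. Excluding such states is the new content of this paper. To my knowledge it was not known for hydrogen at arbitrary amplitude, for any polarization.

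### Setting and strategy

Rescale so that $\omega=1$. Let $a(t)$ be the trigonometric polynomial with mean zero and $\ddot a=2\mathcal E$. We use three equivalent equations:
$$i\partial_t\phi=H(t)\phi,\qquad H(t)=-\Delta+i\dot a\cdot\nabla+V;\tag{1.4}$$
$$\Phi=e^{-i\dot a\cdot x/2}\phi,\qquad i\partial_t\Phi=(-\Delta+V+Q)\Phi,\qquad Q=\mathcal E\cdot x-|\dot a|^2/4;\tag{1.5}$$
$$\psi(t,x)=\phi(t,x-a(t)),\qquad i\partial_t\psi=(-\Delta+V_t)\psi,\qquad V_t(x)=V(x-a(t)).\tag{1.6}$$
Equation (1.5) differs from (1.1) by a time-dependent phase. The operators $H(t)$ are self-adjoint on $H^2$ and generate a unitary propagator $U(t,s)$. We take $U=U(2\pi,0)$ as the monodromy operator. Its *threshold* is the point $1$.

An eigenvector of $U$ gives a solution $\phi\in C(\mathbb R;L^2)$ with
$$\phi(t+2\pi)=e^{-2\pi i\lambda}\phi(t),\qquad 0\le\lambda<1.$$
We expand functions with this quasi-periodicity as $f=\sum_ne^{-iE_nt}f_n$, where $E_n=\lambda+n$.

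In §§2–6 we assume that **$\lambda>0$ or $Z>0$**, and prove that $\phi=0$. Section 7 treats the threshold for compactly supported $V$, and §8 treats the continuous spectrum.

The first step shows that, in every distant half-space, $\psi$ is a superposition of exponentials whose exponents lie essentially in a forward light cone. This lets us continue $\phi$ to complex time, with finite order in $w=e^{-it}$. Now take a distant point $x$ perpendicular to the major axis of polarization. It lies in two almost opposite half-spaces. In one or the other, the displacement $a(t)$ forces $\phi(t,x)$ to be very small, unless $w$ lies in certain thin sectors. The maximum principle removes these sectors, and the resulting decay is too fast for a nonzero solution.

The use of Phragmén–Lindelöf in $e^{-it}$ comes from the one-dimensional argument in [3]. The geometry of cones and tubes is borrowed from the theory of Wightman functions.

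Dot products and squares of complex vectors are bilinear. Once $e$ is fixed, we write $x=(x_1,x')$ with $x_1=e\cdot x$. We write $B_R$ for the ball $|x|<R$.

## 2. Exponential decay

Away from the threshold, results of this type are in [8]. We need the threshold as well. The proof uses Kato's radial energy method, in a form close to [10].

**Lemma 1.** *Let $\alpha=\frac12\sqrt{1-\lambda}$. Then $e^{\alpha|x|}\psi\in L^2([0,2\pi]\times\mathbb R^3)$.*

*Proof.* Put $r=|x|$ and $L_n=-\Delta-Z/r-E_n$. Let $\delta=1$ if $\lambda>0$, and $\delta=Z/2$ otherwise. Take a smooth $0\le\chi_0\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define a bounded weight by
$$F(0)=0,\qquad F'(r)=\frac{\alpha r_1}{r_1+r}\,\chi_0(r/r_2).$$
With $G=rF'$ we have $(r^2(F'^2-F''))'=2GG'-rG''$. This is nonnegative for $r\le r_2$, where $G$ is increasing and concave. Elsewhere it is $O_{r_1}(1/r_2)$. Choose $r_2$ so large that it is at least $-\delta$ everywhere.

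We claim that, for $u\in H^2$ supported in $r\ge R_0$,
$$\|e^Fu\|\le C\langle n\rangle^{-1/2}\|r^{3/2}e^FL_nu\|,\tag{2.1}$$
with $C$ and $R_0$ independent of $n$ and of the weight. For $n<0$ this follows from
$$\operatorname{Re}\langle e^{2F}u,L_nu\rangle\ge\int\big(|E_n|-\alpha^2-|Z|/R_0\big)|e^Fu|^2\ge\tfrac12|E_n|\,\|e^Fu\|^2.$$

For $n\ge0$, restrict to one spherical harmonic, with angular eigenvalue $\Lambda\ge0$. The functions $v=re^Fu$ and $g=-re^FL_nu$ satisfy
$$v''-2F'v'+(K-\Lambda/r^2)v=g,\qquad K=E_n+Z/r+F'^2-F''.$$
Set $J=|v'|^2+(K-\Lambda/r^2)|v|^2$ and $q=r^2/(1+\varepsilon r)$. Since $(q/r^2)'\le0$ and $q^2/q'\le r^3$,
$$\begin{aligned}(qJ)'&=(q'+4qF')|v'|^2+\big[(qK)'-\Lambda(q/r^2)'\big]|v|^2+2q\operatorname{Re}(g\bar v')\\&\ge(qK)'|v|^2-r^3|g|^2.\end{aligned}$$
As $J$ is integrable, $qJ\to0$ along a sequence $r\to\infty$. Integrate, and let $\varepsilon\to0$. Fatou's lemma applies because $(qK)'$ is bounded below uniformly in $\varepsilon$. We obtain
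$$\int(2E_nr+Z-\delta)|v|^2dr\le\int r^3|g|^2dr.$$
For large $R_0$, the coefficient on the left is at least $c\langle n\rangle$. This proves (2.1).

Let $u=\chi\psi$, where $\chi=0$ for $r\le R$ and $\chi=1$ for $r\ge R+1$. For large $r$ we have $L_n\psi_n=-((V_t+Z/r)\psi)_n$, and $V_t+Z/r=O(r^{-2})$. Elliptic regularity gives $u_n\in H^2$, and Caccioppoli's inequality gives
$$\sum_n\langle n\rangle^{-1}\|[\Delta,\chi]\psi_n\|^2<\infty.$$
Square (2.1) and sum over $n$. In space-time norms,
$$\|e^Fu\|\le C_R+CR^{-1/2}\|e^Fu\|.$$
Fix $R$ large and absorb the last term. Then let $r_2\to\infty$ and $r_1\to\infty$. ∎

From now on $m=\alpha/10$, so $0<m\le1/20$.

## 3. The light-cone representation

Let $\mathcal K$ be the Hilbert space of quasi-periodic $L^2_{\rm loc}$ functions of $t$. The operator $D=i\partial_t$ is self-adjoint on $\mathcal K$. By Lemma 1, the spatial Fourier transform $\hat\psi(\xi)\in\mathcal K$ is holomorphic for $|\operatorname{Im}\xi|<10m$.

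Fix $e$ and a large $X$. Put $u=\chi\psi$, where $\chi=\chi(x_1)$ is smooth, vanishes for $x_1\le X$, and equals $1$ for $x_1\ge X+1$. Define
$$\tilde u(\zeta,\eta)=\int e^{\zeta x_1-i\eta\cdot x'}u\,dx\in\mathcal K.$$
For $\operatorname{Re}\zeta<4m$ and $|\operatorname{Im}\eta|<4m$, this function is holomorphic, and it and its first derivatives are $O(e^{X\operatorname{Re}\zeta})$. Moreover,
$$\hat\psi(i\zeta,\eta)-\tilde u(\zeta,\eta)\ \text{ extends holomorphically to }\operatorname{Re}\zeta>-4m,\ |\operatorname{Im}\eta|<4m,\tag{3.1}$$
because $\psi-u$ vanishes for $x_1\ge X+1$.

Transforming (1.6) and using (V3) gives
$$(D+\zeta^2-\eta^2)\tilde u=\tilde f+T\tilde u,\tag{3.2}$$
where $f=2\partial_1(\chi'\psi)-\chi''\psi$ and
$$(Tv)(\zeta,\eta)=\int e^{k\,e\cdot a(t)-i\ell\cdot a(t)}\,v(\zeta-k,\eta-\ell)\,d\mu(k,\ell).$$
The function $\tilde f$ is entire in $\zeta$, and $\|\tilde f\|\le C\langle\zeta\rangle e^{(X+1)\operatorname{Re}\zeta}$ for $\operatorname{Re}\zeta\ge0$. The multiplier in $T$ has norm at most $e^{k\|a\|_\infty}$. Finally,
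$$\mathcal R=(D+\zeta^2-\eta^2)^{-1}\quad\text{satisfies}\quad\|\mathcal R\|\le|\operatorname{Im}(\zeta^2-\eta^2)|^{-1}.\tag{3.3}$$

**Lemma 2.** *The function $\hat\psi$ continues holomorphically to $\{\xi\in\mathbb C^3:\xi^2\notin(-\infty,-4m^2]\}$.*

*Proof. Step 1: the set $\operatorname{Im}\xi^2\ne0$.* Let $\xi=p+iq$ with $p\cdot q\neq0$, and take $e=q/|q|$. We continue $\hat\psi$ along the segment $p+i\sigma q$, $0\le\sigma\le1$. On this segment $\zeta=\sigma|q|-ip_1$ and $\eta=p'$, with $p_1\ne0$. For large $L$ it lies in the convex set
$$\mathcal O=\{\operatorname{Re}\zeta+|\operatorname{Re}\eta|<L,\ \ |\operatorname{Im}\zeta+p_1|<|p_1|/2,\ \ |\operatorname{Im}\eta|<\delta\}.$$
This set is stable under the translations in $T$. On its bounded part $\operatorname{Re}\zeta\ge m$,
$$|\operatorname{Im}(\zeta^2-\eta^2)|\ge m|p_1|-2L\delta>0$$
if $\delta<m$ is small enough.

Take a smooth $\vartheta(\operatorname{Re}\zeta)$ equal to $0$ below $2m$ and to $1$ above $3m$. Consider
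$$v=(1-\vartheta)\tilde u+\vartheta\mathcal R(\tilde f+Tv)$$
in the space of $C^1$ functions on $\mathcal O$ with norm $\sup e^{-X\operatorname{Re}\zeta}(\|v\|+\|dv\|)$. The operator $\vartheta\mathcal RT$ has norm $O(1/X)$. So for large $X$ there is a unique solution.

The same uniqueness on $\mathcal O\cap\{\operatorname{Re}\zeta<4m\}$ shows that $v=\tilde u$ there. It follows that $\bar\partial v=\vartheta\mathcal RT\bar\partial v$ on all of $\mathcal O$. Indeed, both sides vanish for $\operatorname{Re}\zeta<4m$, and for $\operatorname{Re}\zeta>3m$ we can differentiate the equation. Contraction in the weighted supremum norm gives $\bar\partial v=0$.

By (3.1), $\hat\psi$ continues to a convex neighborhood of the segment. That neighborhood contains the segments of all nearby $\xi$. Hence these continuations define one holomorphic function on $\{\operatorname{Im}\xi^2\ne0\}\cup\{|\operatorname{Im}\xi|<10m\}$.

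*Step 2: real values of $\xi^2$.* For $c>-4m^2$, the complex surface $\Sigma=\{\xi\ne0:\xi^2=c\}$ is connected and meets $\{|\operatorname{Im}\xi|<10m\}$. The set of points of $\Sigma$ across which $\hat\psi$ extends is therefore open and nonempty. We show that it is closed.

Near a limit point choose holomorphic coordinates $(s,y)$ with $s=\xi^2-c$. Arrange that $(0,0)$ is a point of extension and that the unit polydisc in $y$ contains the limit point. Expand $\hat\psi=\sum_\gamma c_\gamma(s)y^\gamma$ near $(0,0)$.

The subharmonic functions $|\gamma|^{-1}\log^+\|c_\gamma(s)\|$, $\gamma\neq0$, are uniformly bounded on a small disc in $s$. By Step 1 they tend to $0$ at every nonreal $s$ as $|\gamma|\to\infty$. Dominated convergence and the sub-mean-value inequality make this convergence locally uniform, as in Hartogs' lemma. Thus the series converges on the whole unit polydisc for all small $s$, which proves closedness.

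The local extensions agree with each other, since $\{\operatorname{Im}\xi^2\ne0\}$ is dense. ∎

Now fix $e$ and one large $X$, and let $\eta$ be real. By Lemma 2 and (3.1), $\tilde u$ extends holomorphically to $\zeta\notin[\sqrt{4m^2+\eta^2},\infty)$. This set of pairs $(\zeta,\eta)$ is stable under the translations in $T$. On the translates of any compact subset, $\tilde u=O(e^{X\operatorname{Re}\zeta})$, because the translated points with $\operatorname{Re}\zeta\ge0$ stay in a compact subset. So $T\tilde u$ is holomorphic in $\zeta$, and (3.2) persists.

**Lemma 3.** *Put $\kappa_\eta=\sqrt{m^2+\eta^2}$. For $\operatorname{Re}\zeta\ge0$ and $\eta\in\mathbb R^2$,*
$$\|\tilde u(\zeta,\eta)\|\le C\exp\Big((X+2)\operatorname{Re}\zeta+C\operatorname{dist}(\zeta,[\kappa_\eta,\infty))^{-2}\Big).$$

*Proof.* Write $s=\operatorname{Re}\zeta$. First fix $\operatorname{Im}\zeta$, with $y=|\operatorname{Im}\zeta|>0$. For a large constant $B$ set
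$$b(s)=1+\frac{B}{y\sqrt s},\qquad \varpi(s)=\exp\Big(Xs+\int_0^{\max(s,0)}b\Big).$$
Let $M_L<\infty$ be the supremum of $\|\tilde u\|/\varpi(s)$ over $s+|\eta|\le L$. For $s\le m$ this quotient is at most $C$. For $s\ge m$, since $b$ decreases,
$$\varpi(s-k)/\varpi(s)\le e^{-(X+b(s))k}+e^{-Xk-mb(s)}.$$
Hence (V3) gives $\|T\tilde u\|\le CM_L\varpi(s)/b(s)$. By (3.2) and (3.3),
$$\frac{\|\tilde u\|}{\varpi(s)}\le\frac{C}{sy}\Big(\langle\zeta\rangle+\frac{M_L}{b(s)}\Big)\le C(1+y^{-1})+\frac{C}{B\sqrt m}M_L.$$
Choose $B$, independently of $y$ and $L$, to absorb the last term. Since $\int_0^sb\le2s+B^2/y^2$, we obtain
$$\log\|e^{-(X+2)\zeta}\tilde u\|\le C+Cy^{-2}\qquad(s\ge0).\tag{3.4}$$

This proves the lemma outside the triangle $\{s\ge0,\ y\le(\kappa_\eta-s)/2\}$. In the triangle we use a barrier, as in Levinson's log-log theorem. The function
$$\log\|e^{-(X+2)\zeta}\tilde u\|-C'\operatorname{Re}(\kappa_\eta-\zeta)^{-2}$$
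is subharmonic and bounded above there. On the slanted sides $\operatorname{Re}(\kappa_\eta-\zeta)^{-2}=3/(25y^2)$. On the side $s=0$ we have $\|\tilde u\|\le C$. So for large $C'$ the boundary values are bounded above uniformly in $\eta$. The maximum principle finishes the proof. ∎

For $0<\varepsilon\le m/2$, let
$$\Gamma=\{P=(\kappa+\varsigma)e-i\eta:\ \eta\in e^\perp,\ \kappa\ge\kappa_\eta,\ \varsigma\in\mathbb C,\ |\varsigma|\le\varepsilon\},\qquad \varkappa(P)=\operatorname{Re}(e\cdot P).$$
Let $\mathcal B_X$ be the space of functions $F(x)=\int_\Gamma e^{-P\cdot x}d\nu(P)$ on $x_1\ge X$. It is a Banach space with the quotient norm
$$\|F\|_X=\inf_\nu\int e^{-X\varkappa(P)}d|\nu|.$$

**Proposition 4.** *For each $e$ there are $X_0$ and $C$, independent of $\varepsilon$, such that $\psi\in L^1([0,2\pi];\mathcal B_{X_0})$ with norm at most $Ce^{C/\varepsilon^2}$.*

*Proof.* Take $X_0=X+3$ and $x_1\ge X_0$. For each $\eta$, write the inversion formula for $\tilde u$ along $\operatorname{Re}\zeta=0$, with a convergence factor $(1+\delta\zeta)^{-2}$. By Lemma 3 we may move the contour to the boundary $\gamma_\eta$ of the $\varepsilon$-neighborhood of $[\kappa_\eta,\infty)$. Let $\delta\downarrow0$ and invert in $\eta$. This gives
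$$\psi(\cdot,x)=\frac1{(2\pi)^3i}\int_{\mathbb R^2}\int_{\gamma_\eta}e^{-\zeta x_1+i\eta\cdot x'}\tilde u(\zeta,\eta)\,d\zeta\,d\eta.$$
On $\gamma_\eta$ we have $\operatorname{Re}\zeta\ge|\eta|-\varepsilon$ and $e^{-X_0\operatorname{Re}\zeta}\|\tilde u\|\le Ce^{C/\varepsilon^2-\operatorname{Re}\zeta}$. Fubini's theorem gives the claim. ∎

## 4. Complex time in a half-space

For $y\in\mathbb C^3$ define
$$d_e(y)=\operatorname{Re}y_1-|\operatorname{Im}y'|.$$
This function is superadditive and positively homogeneous, and $|d_e(y)|\le2|y|$.

**Proposition 5.** *For each $e$ and $\varepsilon\in(0,m/2]$ there are $X$ and $C$ with the following property. Let $x\in\mathbb R^3$, let $S>0$, and let $I$ be an open interval. Suppose that*
$$d_e\big(x+a(\theta+is)-a(\theta+is')\big)\ge X+2S\qquad(\theta\in I,\ 0\le s'\le s\le S).\tag{4.1}$$
*Then $\phi(\cdot,x)$ and $\nabla\phi(\cdot,x)$ extend continuously to $I+i[0,S]$, holomorphically in the interior. With $y=x+a(t)$, they satisfy*
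$$|\phi(t,x)|+|\nabla\phi(t,x)|\le C\exp\Big(S+2\varepsilon|y|-\frac m2\sqrt{d_e(y)\operatorname{Re}y_1}\Big).\tag{4.2}$$

*Proof.* Identify $(k,\ell)$ with $K=ke-i\ell$. Then $\Gamma+K\subset\Gamma$. So, for large $X$, multiplication by $V_t$ is bounded on $\mathcal B_X$ and depends continuously on $t$. Also $\Delta:\mathcal B_X\to\mathcal B_{X+1}$ is bounded.

For $P\in\Gamma$ we have $P^2=\kappa^2-\eta^2+\varsigma(2\kappa+\varsigma)$. Here $\kappa^2-\eta^2>0$, and the last term has modulus at most $\varkappa(P)$. Therefore
$$|e^{i\tau P^2}|\le e^{\varkappa(P)|\tau|}\qquad(\operatorname{Im}\tau\ge0).\tag{4.3}$$

*Step 1: the Dyson series for real time.* For real $\tau$, multiplication of $\nu$ by $e^{i\tau P^2}$ defines a contraction $e^{i\tau\Delta}:\mathcal B_X\to\mathcal B_{X+|\tau|}$. We check that it is independent of the choice of $\nu$.

Suppose $\nu$ represents $F=0$. By analyticity, $F(x_1+iz_1,x'+z')=0$ for real $z$. Write $P=\zeta e-i\eta$. For $\delta>0$ there is a decaying Gaussian $G_\delta$ with
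$$e^{i\tau P^2-\delta(\zeta^2+\eta^2)}=\int G_\delta(z)e^{-i\zeta z_1+i\eta\cdot z'}dz.$$
Since $|\operatorname{Im}\zeta|\le\varepsilon$, Fubini's theorem gives $\int e^{i\tau P^2-\delta(\zeta^2+\eta^2)}e^{-P\cdot x}d\nu=0$. Now let $\delta\downarrow0$.

Proposition 4 and (1.6) show that $\psi$ is absolutely continuous with values in $\mathcal B_{X_0+1}$. It is therefore $C^1$ with values in $\mathcal B_{X_0+2}$, and bounded there by quasi-periodicity. Fix a large $X_1\ge X_0+2$ with $\int e^{-kX_1}d|\mu|\le1$.

Differentiating $e^{i(t-t')\Delta}\psi(t')$ in $t'$ gives Duhamel's formula, which we iterate. After $j$ steps the remainder has norm at most $C(C|t-t_0|)^j/j!$ in $\mathcal B_{X_1+|t-t_0|}$. Let $\nu$ represent $\psi(t_0)$, with $\int e^{-X_1\varkappa}d|\nu|\le C$. Then
$$\psi(t,y)=\sum_{j\ge0}(-i)^j\int d\nu(P_0)\prod_{l=1}^jd\mu(K_l)\int_{t_0}^tdt_j\cdots\int_{t_0}^{t_2}dt_1\ e^{\Xi_j},\tag{4.4}$$
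$$\Xi_j=i\sum_{l=0}^jP_l^2(t_{l+1}-t_l)-P_0\cdot y-\sum_{l=1}^jK_l\cdot(y-a(t_l)),$$
where $P_l=P_0+K_1+\dots+K_l$ and $t_{j+1}=t$.

*Step 2: continuation.* Put $y=x+a(t)$. For fixed $P_0$ and $K_l$, the iterated time integral in (4.4) is entire in $t$. To estimate it at $t=\theta+is$, take $t_0\in I$ with $|\theta-t_0|<1$. Integrate from $t_0$ to $\theta$ and then vertically.

Let $Y=X_1+2+S$. If $X$ is large, (4.1) gives $d_e(y)\ge2Y$, and $d_e(y-a(t'))\ge Y$ along the path. In particular,
$$|e^{-K_l\cdot(y-a(t_l))}|\le e^{-k_lY}.$$
Since $\varkappa(P_l)\le\varkappa(P_j)$, (4.3) bounds the product of the free factors by $e^{(1+S)\varkappa(P_j)}$. A gradient in $x$ costs a further factor $|P_j|\le Ce^{\varkappa(P_j)}$.

For $P_0$ we use the inequality $\kappa A-|\eta|B\ge\sqrt{\kappa^2-\eta^2}\sqrt{A^2-B^2}$, valid for $A\ge B\ge0$. Take $A=\operatorname{Re}y_1-Y$ and $B=|\operatorname{Im}y'|$. Then $A-B\ge d_e(y)/2$ and $A+B\ge\operatorname{Re}y_1/2$, so
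$$\operatorname{Re}(P_0\cdot y)\ge Y\varkappa(P_0)+\frac m2\sqrt{d_e(y)\operatorname{Re}y_1}-2\varepsilon|y|.$$

Finally $\varkappa(P_j)=\varkappa(P_0)+\sum_l k_l$. Thus the $j$-th term of (4.4) and its gradient are bounded by
$$C\,\frac{(1+S)^j}{j!}\exp\Big(2\varepsilon|y|-\frac m2\sqrt{d_e(y)\operatorname{Re}y_1}\Big).$$
The bounds are locally uniform, so dominated convergence gives the extension and (4.2). Different choices of $t_0$ give the same boundary values, and hence the same extension. ∎

## 5. Two interior estimates

**Lemma 6.** *Let $R\ge1$, and let $v\in H^2$ be supported in $\overline{B_R}$. Then*
$$\|Vv\|\le\tfrac12\|(\Delta+E)v\|+CR\|v\|\qquad(E\in\mathbb R),\tag{5.1}$$
$$\|v\|\le CRE^{-1/2}\big(\|(\Delta+E-V)v\|+R\|v\|\big)\qquad(E>0).\tag{5.2}$$

*Proof.* Put $f=(\Delta+E)v$. The operator $\Delta+E$ has a fundamental solution bounded by $(4\pi|x|)^{-1}$, so $\|v\|_\infty\le C\sqrt R\,\|f\|$. By (V1), $\|V1_{|V|>L}\|_2\le CL^{-1/2}$. Taking $L$ to be a large multiple of $R$ gives (5.1).

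Rellich's identity and Poincaré's inequality give
$$\|\nabla v\|^2+E\|v\|^2=-2\operatorname{Re}\langle f,x\cdot\nabla v+v\rangle\le CR\|f\|\,\|\nabla v\|.$$
Thus $\sqrt E\|v\|\le CR\|f\|$. Combining this with (5.1) gives (5.2). ∎

Write $Q=\sum_{|j|\le2N}Q_j(x)e^{-ijt}$, so that $|Q_j(x)|\le C\langle x\rangle$.

**Lemma 7.** *As an $L^2_{\rm loc}$-valued function, $\phi$ extends continuously to $\operatorname{Im}t\ge0$, holomorphically in the interior, and*
$$\|\phi(t)\|_{L^2(B_R)}\le\exp\big(C(R+e^{N\operatorname{Im}t})^9\big).\tag{5.3}$$

*Proof.* Let $S\ge1$ and $R\ge C_0e^{NS}$, with $C_0$ large. If $R\le|x|\le2R$, then (4.1) holds with $I=\mathbb R$ and $\varepsilon=m/2$ for one of the six coordinate directions. On this annulus, $\Phi$ and $\nabla\Phi$ therefore extend quasi-periodically to $0\le\operatorname{Im}t\le S$, with bound $e^{CR^2}$.

Put $\chi=\chi_0(|x|/R)$, $v=\chi\Phi$ and $g=[\Delta,\chi]\Phi$. By (1.5),
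$$(\Delta+E_n-V)v_n=\sum_{|j|\le2N}Q_jv_{n-j}+g_n.$$
Since $-\Delta+V$ is essentially self-adjoint on $C_c^\infty$ with domain $H^2$, we have $v_n\in H^2$. Parseval's identity on $\operatorname{Im}t=S$ gives $\sum_n e^{2nS}\|g_n\|^2\le e^{CR^2}$.

Use the bounded weights $b_n=e^{S\min(n,L)}$. For $|j|\le2N$ they satisfy $b_n\le R^2b_{n-j}$. By (5.2), for $n\ge1$,
$$b_n\|v_n\|\le CR^4n^{-1/2}\sum_{|j|\le2N}b_{n-j}\|v_{n-j}\|+CR\,b_n\|g_n\|.$$
For $n\ge n_0=C'R^8$, with $C'$ large, the first term can be absorbed in $\ell^2$. For $n<n_0$ we use $b_n\le e^{Sn_0}$. Letting $L\to\infty$ gives $\|v_n\|\le e^{CR^9-nS}$.

So the part of the Fourier series of $v$ with $n\ge0$ converges for $\operatorname{Im}t<S$. The rest is continuous on the real axis and has only negative frequencies, so its Poisson extension is holomorphic and bounded. Hence $\|v(t)\|\le e^{CR^9}$ for $0\le\operatorname{Im}t\le S-1$. Undoing the gauge factor proves (5.3). ∎

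**Lemma 8.** *If $\phi(t)$ is supported in a fixed ball for all real $t$, then $\phi=0$.*

*Proof.* As above, $\Phi_n\in H^2$. For $\tau>0$ put $v_n=e^{\tau x_1}\Phi_n$. Then
$$g_n:=(\Delta+E_n+\tau^2)v_n-2\tau\partial_1v_n=Vv_n+\sum_jQ_jv_{n-j}.$$
By Plancherel's theorem,
$$\|g_n\|^2=\|(\Delta+E_n+\tau^2)v_n\|^2+4\tau^2\|\partial_1v_n\|^2.$$
So (5.1) gives $\|g_n\|\le C\sum_{|j|\le2N}\|v_{n-j}\|$, and Poincaré's inequality gives $\tau\|v_n\|\le C\|g_n\|$. Here $C$ is independent of $n$ and $\tau$. Sum the squares and take $\tau$ large. ∎

## 6. Absence of bound states

Put $w=e^{-it}$ and $W=w^N$. The half-plane $\operatorname{Im}t\ge0$ corresponds to $|w|\ge1$, and there
$$a(t)=Wb+O(|w|^{N-1}),\qquad 0\ne b\in\mathbb C^3.$$
Shift time so that $b^2\ge0$. In suitable orthonormal coordinates we then have $b=(b_1,ib_2,0)$, with $b_1\ge b_2\ge0$ and $b_1>0$.

Fix
$$\sigma=\frac1{2N-1},\qquad\gamma=40N,\qquad\beta=\frac{\pi}{6\gamma},\qquad e_\pm=(\pm\cos\beta,\sin\beta,0).$$
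Let $e_2=(0,1,0)$ and $h\in C_c^\infty(B_1)$. For large $\rho$ define
$$F_\rho(w)=e^{i\lambda t}\int\phi(t,x)h(x-\rho e_2)\,dx.$$
By Lemma 7, $F_\rho$ is holomorphic for $|w|>1$ and continuous for $|w|\ge1$. Its Laurent coefficients are
$$c_n(\rho)=\int\phi_n(x)h(x-\rho e_2)\,dx.$$
We work in the annulus $1\le|W|\le z_*$, where $z_*=\rho^{1+\sigma}\le\rho^2$. In this annulus
$$|w|^{N-1}\le\rho^{1-\sigma},\qquad\operatorname{Im}t\le2\log\rho,\qquad\log|F_\rho|\le C\rho^{18}.\tag{6.1}$$

**Step 1: decay outside thin sectors.** Write $W=|W|e^{i\vartheta}$. Direct computation gives
$$d_{e_+}(Wb)=|W|\min\big\{(b_1+b_2)\cos(\vartheta+\beta),\ (b_1-b_2)\cos(\vartheta-\beta)\big\},$$
and $\operatorname{Re}(e_+\cdot Wb)$ is $|W|$ times the mean of the same two numbers. Consequently,
$$\begin{aligned}d_{e_+}(Wb)&\ge0&&\text{if }|\vartheta|\le\tfrac\pi2-\beta,\\ \operatorname{Re}(e_+\cdot Wb)&\ge b_1|W|\sin\beta&&\text{if }|\vartheta|\le\tfrac\pi2-2\beta.\end{aligned}$$
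The same statements hold for $e_-$, with $\vartheta-\pi$ in place of $\vartheta$.

Let $|x-\rho e_2|\le1$. Suppose $\vartheta$ is within $\pi/2-\beta$ of $0$ or $\pi$, and take $e=e_+$ or $e_-$ accordingly. For $t=\theta+is$ and $0\le s'\le s$,
$$a(t)-a(\theta+is')=(1-e^{N(s'-s)})Wb+O(\rho^{1-\sigma}).$$
So the left side of (4.1) is at least $\rho\sin\beta-C\rho^{1-\sigma}$. For each fixed $\varepsilon$, Proposition 5 therefore applies with $S=N^{-1}\log z_*$, once $\rho$ is large. Integrated against $h(\cdot-\rho e_2)$, its extension agrees with that of Lemma 7, since the boundary values agree.

Call $w$ *good* if $\vartheta$ is within $\pi/2-2\beta$ of $0$ or $\pi$. For good $w$, the point $y=x+a(t)$ satisfies
$$d_e(y)\ge c\rho,\qquad\operatorname{Re}(e\cdot y)\ge c(\rho+|W|),\qquad|y|\le C(\rho+|W|).\tag{6.2}$$
By (4.2),
$$\log|F_\rho(w)|\le C_\varepsilon\log\rho+C_1\varepsilon(\rho+|W|)-c_*\sqrt{\rho|W|}.\tag{6.3}$$
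The constants $C_1$ and $c_*>0$ do not depend on $\varepsilon$.

**Step 2: the thin sectors.** There remain $2N$ sectors. On each, one of $z=\pm iW$ is a conformal coordinate with range $1\le|z|\le z_*$, $|\arg z|\le2\beta$. We claim that there
$$\log|F_\rho|\le C'_\varepsilon\sqrt\rho+C_1\varepsilon(\rho+2\operatorname{Re}z)-c_*\sqrt\rho\operatorname{Re}\sqrt z+C_2\rho^{18}\operatorname{Re}(z/z_*)^\gamma.\tag{6.4}$$
The right side is harmonic, and $\operatorname{Re}z^\gamma\ge|z|^\gamma/2$ in the sector. It suffices to check the boundary.

- On the straight sides, (6.4) follows from (6.3).
- On $|z|=1$, it holds for large $C'_\varepsilon$, since $|F_\rho|\le\|h\|\,\|\phi(0)\|$.
- On $|z|=z_*$, it holds for large $C_2$, by (6.1).

The maximum principle proves (6.4).

Fix a large $M$, take $\varepsilon=1/M$, and consider the circle $|W|=M\rho$. Since $\sigma\gamma>18$, the last term of (6.4) tends to $0$ on this circle as $\rho\to\infty$. Thus (6.3) and (6.4) give
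$$\limsup_{\rho\to\infty}\frac1\rho\log\max_{|W|=M\rho}|F_\rho|\le3C_1-\tfrac12c_*\sqrt M.$$
Cauchy's estimate gives $|c_n(\rho)|\le(M\rho)^{-n/N}\max_{|W|=M\rho}|F_\rho|$. Since $M$ is arbitrary,
$$c_n(\rho)=O(e^{-A\rho})\quad\text{as }\rho\to+\infty,\qquad\text{for every }n\text{ and every }A.\tag{6.5}$$

**Step 3: this decay is too fast.** We have
$$c_n(\rho)=\frac1{2\pi}\int_0^{2\pi}e^{iE_nt}\int\psi(t,x+a(t)+\rho e_2)\,h(x)\,dx\,dt.$$
Apply Proposition 4 with $e=e_2$. It shows that $c_n$ extends holomorphically to a half-plane $\operatorname{Re}\rho\ge\rho_0$, where $\rho_0$ is independent of $n$, $h$ and $\varepsilon$. There
$$|c_n(\rho)|\le C\exp\big(C\varepsilon^{-2}+\varepsilon|\operatorname{Im}\rho|\big)\qquad(0<\varepsilon\le m/2).$$
Optimizing in $\varepsilon$ gives $|c_n(\rho)|\le C\exp(C|\operatorname{Im}\rho|^{2/3})$. So, for large $C'$, the function
$$G(z)=e^{-C'z^{2/3}}c_n(\rho_0+z)$$
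is bounded for $\operatorname{Re}z\ge0$.

By (6.5), $e^{Az}G(z)$ is bounded on the positive real axis as well as on the imaginary axis. Phragmén–Lindelöf in the two quadrants shows that it is bounded in the half-plane. It is then bounded by its supremum on the imaginary axis, which does not depend on $A$. Letting $A\to\infty$ gives $G=0$.

Since $n$ and $h$ were arbitrary, $\phi(t,\cdot)$ vanishes on $\bigcup_{\rho>\rho_0}(\rho e_2+B_1)$ for every $t$. Proposition 4 in the six coordinate directions shows that, for almost every $t$, $\phi(t,\cdot)$ is real analytic outside a fixed cube. That region is connected, so $\phi$ vanishes there. Lemma 8 gives $\phi=0$.

Thus **$U$ has no eigenvalue other than possibly $1$, and none at all if $Z>0$.**

## 7. The threshold for compactly supported potentials

Let $V$ have compact support, and let $\lambda=0$. Outside a ball, $(\Delta+n)\psi_n=0$.

The function $\psi^\flat=\psi-\psi_0$ solves (1.6) outside that ball and has no zero mode. Estimate (2.1) holds for $n\ne0$, with $Z=0$ and $\delta=1$. Sections 2–4 use the equation only outside a ball, so they apply to $\psi^\flat$.

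The mode $\psi_0\in L^2$ is harmonic outside a ball. Hence $\psi_0=|x|^{-1}*\varrho$ outside a larger ball, with $\varrho\in C_c^\infty$. Unless it vanishes there, it has a leading multipole $Y(x/|x|)|x|^{-l-1}$, where $Y\ne0$ is a spherical harmonic of degree $l$. Then $\varrho$ annihilates harmonic polynomials of degree less than $l$.

For $K=|\ell|e-i\ell$ we have $K^2=0$, so the powers of $K\cdot x$ are harmonic. Therefore
$$\int e^{K\cdot x}\varrho(x)\,dx=O(|\ell|^le^{X|\ell|})$$
for some $X$. By (1.3), $\psi_0$ extends holomorphically to $d_e(y)>X$. For $d_e(y)\ge2X$ its gradient is bounded, and
$$|\psi_0(y)|\le C\int_0^{2\pi}\frac{d\varphi}{(\operatorname{Re}y_1-|\operatorname{Im}y'|\cos\varphi)^{l+1}}\le C\,d_e(y)^{-l-1/2}(\operatorname{Re}y_1)^{-1/2}.\tag{7.1}$$
So $\phi(t,x)=(\psi^\flat+\psi_0)(t,x+a(t))$ has the exterior continuation needed in Lemma 7, and that lemma still holds.

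Run §6 with $\Delta h$ in place of $h$. The harmonic function $\psi_0$ contributes nothing to Steps 1 and 3. We conclude that $\Delta\psi=0$ outside a ball. Hence $n\psi_n=0$ there, that is, $\psi=\psi_0$ there.

Suppose that $\psi_0$ does not vanish outside this ball. Choose $h$ with $\int h=1$. In the definition of $F_\rho$, replace $e_2$ by any unit vector $\nu$ with $|\nu-e_2|<\frac12\sin\beta$. The bounds (6.1) and (6.2) remain valid. By (7.1), for good $w$ and also for $|w|=1$,
$$|F_\rho|\le C\rho^{-l-1}(1+|W|/\rho)^{-1/2}.$$
In the thin sectors, the argument of Step 2 gives
$$\log|F_\rho|\le C-(l+1)\log\rho-\tfrac12\log|1+z/\rho|+C_2\rho^{18}\operatorname{Re}(z/z_*)^\gamma.$$
Averaging $F_\rho$ over $|W|=M\rho$, we obtain
$$|Y(\nu)|=\lim_{\rho\to\infty}\rho^{l+1}|c_0(\rho)|\le CM^{-1/2}$$
for every large $M$. So $Y$ vanishes on an open set, a contradiction.

Thus $\phi$ is supported in a fixed ball, and Lemma 8 gives $\phi=0$.

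## 8. Absolute continuity and ionization

This last step is standard Mourre theory; compare [8]. We include it to cover all potentials satisfying (V1)–(V3). We use the following result of Fernández, Richard and Tiedra de Aldecoa [11, Theorem 2.7 and Proposition 2.9].

> Let $U$ be unitary and $A$ self-adjoint, with $\tau\mapsto e^{-i\tau A}Ue^{i\tau A}$ strongly $C^2$. Suppose that, for an open subset $\Theta$ of the unit circle and some $c>0$,
> $$1_\Theta(U)(U^*AU-A)1_\Theta(U)\ge c\,1_\Theta(U)+\text{compact}.$$
> Then $U$ has no singular continuous spectrum in $\Theta$. Moreover, $\sum_{j\in\mathbb Z}\|\langle A\rangle^{-1}U^j1_{\Theta'}(U)f\|^2<\infty$ for every $f$ and every closed $\Theta'\subset\Theta$ containing no eigenvalue.

Let $p=-i\nabla$. Following Yokoyama [12], take
$$A=\tfrac12\big(x\cdot v(p)+v(p)\cdot x\big),\qquad v(p)=p\langle p\rangle^{-2}.$$
Its unitary group is induced by the flow of $v$ in momentum space, and preserves $H^2$.

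**Regularity.** By (V3), $V=V_c+V_\infty$, where $V_c$ has compact support and $\partial^\gamma V_\infty=O(\langle x\rangle^{-1-|\gamma|})$. By the pseudodifferential calculus, $[V_\infty,A]$ is compact and $[[V_\infty,A],A]$ is bounded. Locally $A$ gains one derivative, so Hardy's inequality shows that $V_cA$, $V_cA^2$ and $AV_cA$ are bounded. Hence
$$i[H(t),A]=(2p-\dot a)\cdot v(p)+i[V,A]$$
and its commutator with $A$ are bounded, uniformly in $t$.

It follows that $e^{-i\tau A}H(t)e^{i\tau A}-H(t)$ is bounded and strongly $C^2$ in $\tau$. By Duhamel's formula, $e^{-i\tau A}U(t,0)e^{i\tau A}$ is strongly $C^2$ too, and
$$U(t,0)^*AU(t,0)-A=\int_0^tU(s,0)^*\,i[H(s),A]\,U(s,0)\,ds.\tag{8.1}$$

**Compactness.** Let $U_0(t,s)$ be the propagator for $V=0$. It is $e^{i(t-s)\Delta}$ composed with a translation of bounded size. The map $f\mapsto1_{B_R}U_0(\cdot,0)f$ is compact from $L^2(\mathbb R^3)$ to $L^2([0,2\pi]\times\mathbb R^3)$. Indeed, it is Hilbert–Schmidt on $|p|\le L$, and by local smoothing it has norm $O(L^{-1/2})$ on $|p|>L$.

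By Duhamel's formula, $U(t,0)-U_0(t,0)$ is therefore compact when $V$ is bounded with compact support. Our $V$ is a limit of such potentials in $L^{5/2}+L^\infty$. The Strichartz estimates make Duhamel's equation a contraction in $L^\infty_tL^2_x\cap L^{10/3}_{t,x}$ on short intervals, as in [13]. So the propagator depends norm-continuously on $V\in L^{5/2}+L^\infty$, and $U(t,0)-U_0(t,0)$ is compact for our $V$ as well.

In particular $f\mapsto1_{B_R}U(\cdot,0)f$ is compact. Since $V_cA=1_{B_R}V_cA$ for large $R$, the contribution of $[V,A]$ to (8.1) is compact.

**The Mourre estimate.** We have $\int_0^{2\pi}\dot a\,dt=0$ and $U_0(2\pi,0)=e^{-2\pi ip^2}$. Writing $\equiv$ for equality modulo compact operators,
$$U^*AU-A\equiv\frac{4\pi p^2}{1+p^2}\ \ge\ c\,|1-e^{-2\pi ip^2}|^2\equiv c\,|1-U|^2.$$
The cited theorem thus applies on every open arc whose closure omits $1$. Hence $U$ has no singular continuous spectrum. With §§6–7, this proves all the spectral assertions of Theorem B.

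**Ionization.** Assume $Z>0$ or that $V$ has compact support. Then $U$ has no eigenvalues, so the vectors $f$ with spectral support away from $1$ are dense. For these vectors, $\langle A\rangle^{-1}U^jf\to0$ as $j\to\pm\infty$.

The operator $1_{B_R}A$ is bounded. By (8.1), $1_{B_R}U(\theta,0)\langle A\rangle$ is therefore bounded uniformly for $0\le\theta\le2\pi$. Thus
$$\sup_{0\le\theta\le2\pi}\|1_{B_R}U(2\pi j+\theta,0)f\|\le C_R\|\langle A\rangle^{-1}U^jf\|\longrightarrow0.$$
By density and unitarity the left side tends to zero for every $f\in L^2$. Since $|\Psi|=|\phi|$, this is (1.2). Theorems A and B are proved. ∎
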